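\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathbf L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fil}{Fil}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

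\title[Relations among Motivic Iterated Integrals]{Relations among Motivic Iterated Integrals over Algebraically Closed Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the relations among iterated integrals in the Hopf algebra of algebraic cycles of Bloch and K\v r\'\i\v z, over an algebraically closed field of characteristic zero. In weights at most seven we prove that the explicit relations of Kupers, Rudenko and Sierra are complete, so that we obtain a presentation. Granting the Beilinson--Soul\'e conjecture, we prove completeness in every weight for polylogarithms of depth at most three. It follows that polylogarithmic complexes compute the $K$-theory of such a field if the Beilinson--Soul\'e conjecture and the depth conjecture hold. The main tool is a map from $K$-theory modulo units to polylogarithms which commutes with specialization.
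\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Throughout, fields have characteristic zero and abelian groups are tensored with $\Q$. To a field $F$, Bloch and K\v r\'\i\v z \cite{BK} attach a graded Hopf algebra $\chi_F$ made of algebraic cycles, whose comodules are their mixed Tate motives. Cycles representing generic iterated integrals were found by Gangl, Goncharov and Levin \cite{GGL} and by Furusho and Jafari \cite{FJ}; for other sequences see \cite{J}, \cite{Lev}. The purpose of these constructions is to approach a prediction of Goncharov \cite{G1}, \cite{G2}: iterated integrals should generate $\chi_F$, and they should satisfy no relations beyond their functional equations.

Kupers, Rudenko and Sierra \cite{KRS1} give this prediction a precise form. They define a graded Lie coalgebra $G(F)$, generated by correlators $\Cor(x_0,\dots,x_n)$ with $x_i\in F$, subject to explicit relations which generalize the five-term relation. In it the iterated integral is
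$$\mathbb I(a;s_1,\dots,s_n;b)=\Cor(s_1,\dots,s_n,b)-\Cor(a,s_1,\dots,s_n).$$
They conjecture that $G(F)$ is the motivic Lie coalgebra, and they prove this for number fields \cite{KRS2}. They leave open the comparison with $\chi_F$ for other fields.

Let $F$ be algebraically closed, for instance $F=\C$, and let $L(F)$ be the Lie coalgebra of indecomposables of $\chi_F$. We construct a natural morphism
$$r:G(F)\To L(F),$$
and our subject is its kernel.

\begin{thm}\label{seven}
If $F$ is algebraically closed, then $r:G_n(F)\to L_n(F)$ is an isomorphism for $n\le 7$.
\end{thm}

This presents $\chi_F$ in weights at most seven, with no conjecture assumed. In higher weights we need a hypothesis.

\begin{defn}
The field $F$ satisfies $\mathrm{BS}(w)$ if $H^i(F,\Q(m))=0$ for $i\le 0$ and $2\le m\le w$.
\end{defn}

The condition is empty for $w\le1$. The Beilinson--Soul\'e conjecture asserts it for all $w$.

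\begin{thm}\label{three}
Let $F$ be algebraically closed and assume $\mathrm{BS}(n-6)$. Then $r$ is injective on the subspace of $G_n(F)$ spanned by the multiple polylogarithms of depth at most three.
\end{thm}

In particular, under this hypothesis every motivic relation $\sum c_i\Li_n(x_i)=0$ follows from the relations defining $G_n(F)$, however complicated the cycle which witnesses it.

Let $B_n(F)\subset G_n(F)$ be the span of the $\Li_n(x)$. In depth one, Goncharov's depth conjecture says that an element of $G_n(F)$, $n\ge2$, whose cobracket lies in $G_{n-1}(F)\wedge F^\times$ belongs to $B_n(F)$. This statement involves only functional equations.

\begin{cor}\label{ktheory}
Let $F$ be algebraically closed and assume $\mathrm{BS}(n)$.
\begin{enumerate}
\item For $i\ge n-6$ we have $K^{(n)}_{2n-i}(F)\cong H^i(\Lambda^\bullet G(F))_n$, as predicted by \cite[Conjecture A.b]{KRS1}.
\item If the depth conjecture holds in depth one and weights at most $n$, then $G_n(F)\cong L_n(F)$, statement (1) holds for all $i$, and the groups $K^{(n)}_{2n-i}(F)$ are the cohomology of
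$$B_n(F)\to B_{n-1}(F)\otimes F^\times\to\cdots\to B_2(F)\otimes\Lambda^{n-2}F^\times\to\Lambda^nF^\times .$$
\end{enumerate}
\end{cor}

{\bf Remark.} These results fall short of the full conjecture. We do not prove injectivity in depth four, which first occurs in weight eight. Section \ref{misc} shows where the argument stops.

For fields other than number fields, the closest earlier results are those of Suslin \cite{Sus} in weight two, of \cite{KRS1} in weight three, and of Bolbachan \cite{Bol} in degree $i=n-1$. Under vanishing hypotheses, de Jeu \cite{dJ} and Kimura \cite{Ki} map modified higher Bloch groups to $K$-theory and to cycles. To detect relations one needs a map in the opposite direction. Ours is built from the rank filtration of Rognes \cite{Ro}, which is also used in \cite{KRS1}. We divide it by the action of the units, so that the map is defined on individual polylogarithms and not only on $K$-theory classes. We also use the depth bound of Rudenko \cite{Ru}, the main theorem of \cite{CRR}, and the idea of \cite{CGRR} of separating weights by distribution relations.

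Section 2 recalls the two Lie coalgebras and defines $r$. Section 3 computes $G(F(t))$. The opposite map $\kappa$ is constructed in Section 4, and Section 5 shows that it commutes with specialization. In Section 6 we join the relevant elements of depth at most three to zero along rational curves. The theorems are proved in Section 7, and Section 8 collects some remarks.

\section{On the Two Lie Coalgebras.}

Complexes are objects of the derived $\infty$-category of $\Q$-vector spaces. Tensor products and colimits are derived, algebras are commutative, and natural transformations are coherent. We write $C(X)$ for rational chains, $H_d=H^{-d}$, and $\ind(B)$ for the derived indecomposables of an augmented algebra $B$.

For a domain $R$ smooth over $\Q$, let $\N_R=\bigoplus_{n\ge0}R\Gamma(\operatorname{Spec}R,\Q(n))$, graded by the weight $n$. Functors of such $R$ are extended to fields by filtered colimits. For a field, $\N$ is the cycle algebra of \cite{BK}; compare \cite{Lev}. Put
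$$\LL(R)=\ind(\N_R)[1],\qquad L(R)=H^0\LL(R).$$
The generators of degree $i$ of a minimal model of $\N$ form $H^{i-1}\LL$, and the quadratic part of its differential is the cobracket. If $H^{>0}\LL=0$, then $L$ is the Lie coalgebra of indecomposables of $\chi=H^0B(\N)$. We shall see that this holds for algebraically closed fields.

\begin{defn}{\bf (Cycles modulo units).}
Put $A_R=\N_R\otimes_{\Lambda^\bullet R^\times}\Q$, where $R^\times$ has weight one and degree one.
\end{defn}

For $n\ge2$ the algebras $A$ and $\N$ have the same indecomposables of weight $n$, so there is a projection $\pr:A(n)[1]\to\LL_n$. For a field, $A(0)=\Q$ and $A(1)=0$.

Now let $E$ be a field. Let $\tilde G_n(E)$ be spanned by symbols $\Cor(x_0,\dots,x_n)$, $x_i\in E$, which are invariant under translations and cyclic permutations. For $n=1$ we identify it with $E^\times$ by $\Cor(0,a)=a$ and $\Cor(0,0)=0$. For $n\ge2$ we impose invariance under scaling and $\Cor(a,0,\dots,0)=0$. Then $\tilde G(E)$ is a Lie coalgebra, with
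\begin{equation}\label{cob}
\delta\Cor(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\Cor(x_j,\dots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n}),
\end{equation}
where indices are taken modulo $n+1$. Thus one cuts a circle from an entry to a gap between entries.

Given a discrete valuation with uniformizer $\pi$ and residue field $k$, define $\Sp:\tilde G(E)\to\tilde G(k)$ as follows. Translate the entries and scale them by a power of $\pi$ until they are integral and not all congruent, then reduce them. This map commutes with $\delta$, and it does not depend on $\pi$ in weights $\ge2$. All this is in \cite[\S2]{CMRR}. On $E(t)$ we write $\Sp_a$ for the specialization at $t=a$.

For a vector space $W$, the cofree Lie coalgebra $\coLie(W)$ consists of nonempty words modulo shuffle products, with $\delta w=\sum_{w=w'w''}w'\wedge w''$. The {\it symbol}
$$\sigma:\tilde G(E(u))\To\coLie(E(u)^\times/E^\times)$$
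is the morphism which extends the projection in weight one. Writing $[a]$ for $u-a$, we have $\sigma\Cor(u,a_1,\dots,a_n)=[a_1|\cdots|a_n]$. Put $\ev[a_1|\cdots|a_n]=\Cor(0,a_1,\dots,a_n)$.

\begin{defn}{\bf (Goncharov Lie coalgebra).}
$G(E)$ is the quotient of $\tilde G(E)$ by the following relations.
\begin{enumerate}
\item Shuffle: $\ev$ vanishes on shuffle products.
\item Decomposition: if $x,y\in E^{n+1}$ and neither has all its entries equal, then
$$\Cor(x)-\Cor(y)=\ev\sigma\Cor(x-uy).$$
\end{enumerate}
\end{defn}

The right side of (2) is a signed sum of terms $\Cor(0,z_1,\dots,z_n)$. Here $z_1,\dots,z_n$ are the ratios $(x_i-x_j)/(y_i-y_j)$ for $n$ different pairs $\{i,j\}$ with $y_i\ne y_j$. This is how the relation is written in \cite{KRS1}.

Let $M(R)=\coprod_{n\ge0}B\GL_n(R)$. Direct sum makes $C(M(R))$ an algebra graded by rank. Let $C_n(R)$ be the part of rank $n$ of its derived indecomposables.

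\begin{thm}\label{krs}{\rm(\cite{GKRW}, \cite[Theorems C.a--C.c]{KRS1})}
For $n\ge2$, $H_dC_n(E)=0$ if $d\le2n-2$. For $n\ge1$, $H_{2n-1}C_n(E)=G_n(E)$, and the cobracket of the indecomposables is given by \eqref{cob} on correlators with distinct entries. For $n=2,3$ the space $G_n(E)$ is spanned by the $\Cor(0,\dots,0,1,x)$.
\end{thm}

We now define $r$. The Thom isomorphism in motivic cohomology is symmetric monoidal in the vector bundle. No higher coherence is involved, because the unit motive has a discrete space of automorphisms. Hence the Euler class is coherently multiplicative. Applying it to $V\otimes\mathcal O(1)$ on $\operatorname{Spec}R\times B\Gm$, we obtain a natural morphism of graded algebras
\begin{equation}\label{chern}
c:C(M(R))\To\N'_R[s],\qquad \N'_R=\bigoplus_n\N_R(n)[2n].
\end{equation}
Here $s$ has weight one and degree zero, and in rank $n$ the map $c$ is the Chern polynomial $\sum c_is^{n-i}$. On indecomposables it induces
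$$r:G_n(E)=H_{2n-1}C_n(E)\To H^0\LL_n(E)=L_n(E).$$
This map respects cobrackets. We choose signs so that it is the identity of $E^\times$ in weight one.

\section{Correlators on the Projective Line.}

\begin{lem}\label{spG}
The maps $\Sp$ descend to $G$, and \eqref{cob} holds in $G$ for arbitrary entries.
\end{lem}

{\bf Proof.} Only the decomposition relation for $n\ge2$ needs to be checked. Let $v$ be the valuation. We may assume that $x_0=y_0=0$ and $\min v(x_i)=\min v(y_i)=0$. For $j\in\Z$ let $\Sp^j$ be the specialization for the Gauss valuation of $E(u)$ in the variable $u'=u/\pi^j$. It sends a letter $[a]$ to $[\overline{a/\pi^j}]$ if $v(a)\ge j$, and to zero otherwise. Therefore $\Sp\circ\ev=\sum_j\ev\circ\Sp^j$, since for a word $[a_1|\cdots|a_n]$ only $j=\min v(a_i)$ contributes. Now $\Sp^j$ commutes with $\sigma$, and $\Sp^j\Cor(x-uy)$ is independent of $u'$ unless $j=0$. So
$$\Sp\ev\sigma\Cor(x-uy)=\ev\sigma\Cor(\bar x-u'\bar y),$$
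and the relation for $(x,y)$ specializes to the relation for $(\bar x,\bar y)$.

Let $\delta':\tilde G\to\Lambda^2G$ be given by \eqref{cob}. We may adjoin indeterminates, since $\Sp$ removes them again. By Theorem \ref{krs}, $\delta'$ kills every relation in which all correlators have distinct entries, and hence every specialization of such a relation. This covers the shuffle relations, and the decomposition relation with $x$ generic and $y$ arbitrary. In the latter only $\Cor(y)$ can have repeated entries, so $\delta'\Cor(y)=\delta\Cor(y)$.\qed

\begin{prop}\label{line}
For $F$ algebraically closed there is an exact sequence
$$0\To G(F)\To G(F(t))\stackrel{\sigma}{\To}\coLie(\Q[F])\To0 .$$
\end{prop}

{\bf Proof.} The first map is split by $\Sp_0$. By the shuffle relations, $[a_1|\cdots|a_n]\mapsto\Cor(t,a_1,\dots,a_n)$ is a well-defined section of $\sigma$. It remains to show that its image and $G_n(F)$ span $G_n(F(t))$ for $n\ge2$. Let $S_d$ be the span of the correlators whose entries are polynomials of degree at most $d$. The $S_d$ exhaust $G_n(F(t))$.

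Take a generator $\Cor(f)$ of $S_d$ with $d\ge2$, and choose $c\in F$ such that the $f_i(c)$ are not all equal. The decomposition relation for $(f,f(c))$ expresses $\Cor(f)$, modulo $S_0$, by terms $\Cor(0,g_1,\dots,g_n)$ with $\deg g_i\le d$ and $g_i(c)=1$. Let $y_i$ be a linear factor of $g_i$ with $y_i(c)=1$, or $y_i=1$ if $g_i=1$. Each $y_i-y_j$ is a constant multiple of $t-c$, and $t-c$ divides $g_i-g_j$. So the decomposition relation gives $\Cor(0,g)-\Cor(0,y)\in S_{d-1}$. Thus $S_d=S_1$.

Finally let $x,y$ be constant. The relation for $(x-ty,y)$ expresses $\Cor(x-ty)-\Cor(y)$ by terms $\Cor(0,z_1-t,\dots,z_n-t)=\Cor(t,z_1,\dots,z_n)$ with $z_i\in F$.\qed

This allows us to import the classical identities.

\begin{cor}\label{import}
Let $\xi$ be a combination of correlators with entries in $\bar\Q(x_1,\dots,x_l)$ whose Hodge realization vanishes for every embedding of this field in $\C$. Let $b\in\bar\Q^l$ be a general point. Then the restriction of $\xi$ to any line through $b$, defined over an algebraically closed field $F$, is zero in $G(F(t))$.
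\end{cor}

{\bf Proof.} The Hodge realization determines the maximal iterated cobracket. So the restriction has symbol zero, and it equals the constant $\xi(b)$. Taking the line from $b$ to the generic point, we see that $\xi(b)\in G(\bar\Q)$ vanishes in all Hodge realizations. But $G(\bar\Q)$ is the Lie coalgebra of mixed Tate motives over $\bar\Q$ \cite{KRS2}, on which these realizations are jointly injective \cite[\S2]{DG}.\qed

\section{$K$-theory Modulo Units.}

\begin{thm}\label{kappa}
For $n\ge2$ there is a map $\kappa:A_E(n)[1]\to G_n(E)$, natural in the field $E$, such that $\pr:H^1A_E(n)\to L_n(E)$ equals $r\circ\kappa$. Moreover $\pr:H^jA_E(n)\to H^{j-1}\LL_n(E)$ is zero for $j\ge2$.
\end{thm}

If $Y$ is a functor of $R$ with an action of the group $B\Gm(R)$, we denote its homotopy orbits by $\bar Y=Y\otimes_{C(B\Gm)}\Q$.

\begin{lem}\label{units}
On domains smooth over $\Q$, the restriction $\RHom(\bar Y,\LL_n)\to\RHom(Y,\LL_n)$ is an equivalence for $n\ge2$.
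\end{lem}

{\bf Proof.} The algebra $\N_{R[x^{\pm1}]}$ is free over $\N_R$ on one generator of weight one, so $\LL_n(R[x^{\pm1}])=\LL_n(R)$. By adjunction, $\RHom(Z\otimes\Q[\Gm^j],\LL_n)=\RHom(Z,\LL_n)$ for every functor $Z$. Hence $\RHom(Z\otimes\tilde C(B\Gm),\LL_n)=0$, where $\tilde C$ denotes reduced chains. The bar construction builds the cone of $Y\to\bar Y$ from functors of this form.\qed

{\bf Proof of Theorem \ref{kappa}.} Augment $C(M(R))$ by mapping $M(R)$ to a point, and let $\K(R)$ be the indecomposables for this augmentation. This is the rationalized group completion spectrum of $M(R)$, since the two corepresent the same functor. For local $R$ it is connective $K$-theory. Filtering $C(M(R))$ by rank $\le n$ gives a filtration of $\K$ with graded pieces $C_n$. The group $B\Gm$ acts on $M$ by tensor product, preserving the rank and the augmentation, so it acts on
$$Y_n=\K/\Fil_{n-1}\K.$$

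Augment $\N'[s]$ by $s\mapsto1$, and filter it by weight $\le n$. Its indecomposables are $\Q\oplus\bigoplus_i\LL_i[2i-1]$, with $\LL_i$ in filtration $i$. So \eqref{chern} induces a natural map
$$\varphi:Y_n\To\LL_n[2n-1],$$
whose restriction to $C_n$ is the map that defines $r$. By Lemma \ref{units} it extends to $\bar\varphi:\bar Y_n\to\LL_n[2n-1]$.

The Chern character $\ch:\K\to\N'$ is a natural morphism of algebras, and it is an equivalence for fields \cite[\S\S14, 16]{CD}. On $C(B\Gm)=\operatorname{Sym}(R^\times[1])$ it is $\exp(c_1)$, the morphism which extends $R^\times[1]\to\N(1)[2]$. So it induces a morphism of algebras
\begin{equation}\label{ch}
\ch:\bar\K\To\bigoplus_iA(i)[2i],
\end{equation}
which is again an equivalence for fields. Put $\epsilon=(-1)^{n-1}(n-1)!$. We claim that
\begin{equation}\label{agree}
\bar\varphi=\epsilon\,\pr\circ\ch_n\qquad\text{as natural maps }\bar\K\to\LL_n[2n-1].
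\end{equation}
By Lemma \ref{units} it suffices to compare them on $\K=\Q\oplus\K_{\ge1}$. Both vanish on $\Q$. Since $C(B\GL)=\operatorname{Sym}(\K_{\ge1})$, the projection $C(B\GL)\to\K_{\ge1}$ has a natural section, so we may compare them on $C(B\GL)$. There they are $\pr\circ c_n$ and $\epsilon\pr\circ\ch_n$. The class $c_n-\epsilon\ch_n\in H^{2n}(B\GL,\Q(n))$ is a sum of products of classes of positive weight, and $\pr$ kills these. This proves \eqref{agree}.

Let $E$ be a field. By Theorem \ref{krs}, $Y_n(E)$ has no homology below degree $2n-1$, and $H_{2n-1}Y_n(E)=G_n(E)$. The same holds for $\bar Y_n(E)$, because $B\Gm(E)$ is connected. Define $\kappa$ as $\epsilon^{-1}$ times the composite
$$A_E(n)[1]\xrightarrow{\ \ch^{-1}\ }\bar\K(E)[1-2n]\To\bar Y_n(E)[1-2n]\To G_n(E).$$
By \eqref{agree}, $\pr$ factors through $\bar Y_n(E)[1-2n]$. This complex has no cohomology in positive degrees, and $\bar\varphi$ induces $r$ on its $H^0$. Both assertions follow.\qed

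\section{Specialization.}

\begin{thm}\label{special}
For every field $F$ and every $a\in F$ there is an $A_F$-linear graded retraction $\spe_a:A_{F(t)}\to A_F$ such that $\kappa\circ\spe_a=\Sp_a\circ\,\kappa$ on $H^1A_{F(t)}(n)$ for all $n\ge2$.
\end{thm}

The class is not required to be regular at $a$, and this will be essential.

Let $\mathcal D$ be the category of pairs $(O,t)$, where $O\supset\Q$ is a discrete valuation ring of cardinality below a fixed large bound and $t$ is a uniformizer. Morphisms preserve $t$. Write $k=O/t$ and $\mathcal Y(O)=G_n(k)$. A functor $Z$ from $\mathcal D$ to complexes is {\it null} if $\RHom(Z,\mathcal Y)=0$. Null functors are closed under shifts and colimits.

For a functor $X$ on fields, let $X^\flat$ be its left Kan extension along $E\mapsto(E[t]_{(t)},t)$. A morphism from this object to $(O,t)$ is just a homomorphism $E\to O$. By adjunction,
\begin{equation}\label{adj}
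\RHom_{\mathcal D}(X^\flat,\mathcal Y)=\RHom_{\rm fields}(X,G_n).
\end{equation}
Let $\mathcal B$ be the class of functors on $\Q$-algebras generated under shifts and colimits by the $C(BH)$, where $H$ is a finite product of general linear groups. It is closed under tensor products. The bar constructions show that it contains $\K$ and $\bar\K$.

\begin{lem}\label{null}
For $X,X'\in\mathcal B$ the following maps have null cones:
\begin{enumerate}
\item $X^\flat(O)\to X(O)$;
\item $X(O)\otimes X'(O)\to X(O)\otimes X'(k)$.
\end{enumerate}
\end{lem}

We first deduce the theorem from this lemma.

{\bf Proof of Theorem \ref{special}.} Let $E=O[1/t]$, so that $E^\times=O^\times\times t^\Z$. Let $Z$ be the homotopy orbits of $\K(E)$ under $BO^\times$. It is a $\bar\K(O)$-module with an action of the circle $S^1=B(t^\Z)$, and $Z_{hS^1}=\bar\K(E)$. The localization sequence gives a natural exact triangle of $\bar\K(O)$-modules
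$$\bar\K(O)\To Z\stackrel{\partial}{\To}\K(k)_{hBO^\times}[1].$$
With a suitable sign, the composite of $\partial$ with multiplication by $t$ on $\bar\K(O)[1]$ is reduction modulo $t$. Therefore the equivariant map $\bar\K(O)\otimes C(S^1)\to Z$ has the same cone as the reduction map $\bar\K(O)[1]\to\K(k)_{hBO^\times}[1]$. This cone is null by Lemma \ref{null}(2). Taking $S^1$-orbits and using Lemma \ref{null}(1), we find that
\begin{equation}\label{flat}
\bar\K^\flat(O)\To\bar\K(O)\To\bar\K(E)
\end{equation}
has null cone.

Define $\spe$ as the composite of the circle transfer $Z_{hS^1}\to Z[-1]$, the map $\partial$, and the projection to $\bar\K(k)$. It is $\bar\K(O)$-linear, and on $\bar\K(O)$ it is reduction modulo $t$.

Let $f:\bar\K\to G_n[2n-1]$ be the natural map on fields given by $\kappa\circ\ch_n$. We have two natural maps $\Sp\circ f$ and $f\circ\spe$ from $\bar\K(E)$ to $\mathcal Y[2n-1]$. Under \eqref{adj}, the restriction of each to $\bar\K^\flat$ corresponds to $f$. Since \eqref{flat} has null cone, they agree. Now take $O=F[t]_{(t-a)}$, transport $\spe$ by \eqref{ch}, and let $\spe_a$ be its weight-preserving component.\qed

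{\bf Proof of Lemma \ref{null}.} Call $O$ {\it large} if $k$ has infinite transcendence degree. A functor $Z$ which vanishes on large rings is null. Indeed, let $\phi(O)=O[x_1,x_2,\dots]_{(t)}$. Successive specializations at $x_i=0$, last variable first, give a natural retraction of $\mathcal Y\to\mathcal Y\phi$. So $\RHom(Z,\mathcal Y)\to\RHom(Z,\mathcal Y\phi)$ is split injective. But it factors through $\RHom(Z\phi,\mathcal Y\phi)=0$.

We may assume that $X=C(BH)$ and $X'=C(BH')$.

(1) On fields, $\Q[H^p]$ is a direct sum of representable functors, one for each point of the scheme $H^p$. So $X^\flat(O)$ is the subcomplex of the bar complex spanned by the simplices whose matrix entries lie in a subfield of $O$. Let $O$ be large. In homogeneous form, any cycle of such simplices can be coned off by a vertex whose entries have residues algebraically independent over those in the cycle. Hence the homogeneous complex is a free resolution of $\Q$ over $H(O)$, and $X^\flat(O)\simeq X(O)$.

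(2) By the same argument we may replace both bar complexes by the subcomplexes of {\it generic} simplices, those whose entries have algebraically independent residues. We compare these in a fixed degree $p$. Let $x$ and $y$ be the coordinates on $H^p$ and $H'^p$, and put $E_0=\Q(x,y)$. The source is represented by $E_0[t]_{(t)}$. The target is its quotient in which $y$ is remembered only modulo $t$.

Consider the tuples $(x,y_0,\dots,y_q)$ for which all $y_i$ are congruent modulo $t$, and for which $x$, $y_0$ and the $(y_i-y_0)/t$, $i\ge1$, have algebraically independent residues. On large rings these tuples resolve the target, again by coning. For each $q$ they form a representable functor, whose representing ring has residue field
$$E_q=E_0(z_i-z_j:0\le i,j\le q),$$
where $z_i-z_j$ is the residue of $(y_i-y_j)/t$. So $\RHom(-,\mathcal Y)$ of the target is the complex
$$G_n(E_0)\to G_n(E_1)\to G_n(E_2)\to\cdots$$
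with differential $\sum(-1)^id^i$, where $d^i$ omits the index $i$. Its first differential is zero.

Let $h:G_n(E_q)\to G_n(E_{q-1})$ specialize the coordinates of $z_q-z_0$ to $\infty$, one after another. This is unaffected by translations of $z_q$, so $hd^q=1$ and $hd^i=d^ih$ for $i<q$ and $q\ge2$. Hence the complex is exact in positive degrees. It is therefore equivalent to $G_n(E_0)$, which is $\RHom(-,\mathcal Y)$ of the source.\qed

\section{Words and Depth.}

From now on $F$ is algebraically closed. Let $\bar G=G/G_1$, with cobracket $\bar\delta$, and let $P_n\subset G_n$ be the kernel of $\bar\delta$ for $n\ge2$.

\begin{defn}
Put $P^{\rm rat}_n(F)=\{\Sp_1\xi-\Sp_0\xi:\ \xi\in P_n(F(t))\}$.
\end{defn}

This is a subspace of $P_n(F)$. By an affine change of $t$, any two points of $F$ may replace $0$ and $1$.

The depth filtration $D_k\bar G$ is spanned by the correlators with at most $k+1$ nonzero entries, or equivalently by the $\Li_{n_1,\dots,n_j}$ with $j\le k$. It is compatible with $\bar\delta$ and with $\Sp$. We have $D_0=0$, and $G_n\subset D_{n-1}$ by translation. For $m\ge0$ and nonzero $x_i$ put
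$$\psi_m[x_1|\cdots|x_k]=-\Cor(\underbrace{0,\dots,0}_m,a_0,\dots,a_k)\in\bar G_{m+k},\qquad a_i=x_1\cdots x_i,\quad a_0=1.$$
We extend $\psi_m$ linearly to the space $T$ of words in $W=\Q[F^\times]$. Up to sign, $\psi_m[x]$ is $\Li_{m+1}(x)$. By the shuffle relations, $\psi_m[1/x]=(-1)^m\psi_m[x]$, and modulo $D_{k-1}$ the element $\psi_m[x_1|\cdots|x_k]$ is, up to sign, the sum of all $\Li_{n_1,\dots,n_k}(x_1,\dots,x_k)$ of weight $m+k$.

\begin{lem}\label{known}
The following hold in $\bar G(F)$ for $m\ge1$ and $n\ge 2$.
\begin{enumerate}
\item In weight $m+k$, the space $D_k/D_{k-1}$ is spanned by the $\psi_m[x_1|\cdots|x_k]$.
\item $\psi_m$ maps shuffle products of total length $k$ into $D_{k-1}$.
\item $\sum_{y_i^N=x_i}\psi_m[y_1|\cdots|y_k]\equiv N^{-m}\psi_m[x_1|\cdots|x_k]$ modulo $D_{k-1}$.
\item $G_n(F)\subset D_{\lfloor n/2\rfloor}$.
\end{enumerate}
\end{lem}

{\bf Proof.} For generic arguments these are known identities. Statement (1) is \cite[Theorem 1]{CRR}, statements (2) and (3) are the quasi-shuffle and distribution relations \cite{G2}, \cite{CMRR}, and (4) is \cite[Theorem 1.1]{Ru}. Each is an identity whose entries are rational functions of independent variables, roots of the $x_i$ being taken as the variables in (1) and (3). By Corollary \ref{import} it holds along a line through the given point, and we specialize to that point.\qed

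For $m\ge1$, the cuts in \eqref{cob} which contribute to $\bar\delta\psi_m(w)$, for a word $w$ of length $k$, are of three kinds.
\begin{enumerate}
\item[(A)] A cut from some $a_i$ to a gap next to a zero. These give $\sum\psi_{m'}(w')\wedge\psi_{m''}(w'')$, summed over $w=w'w''$ and $m=m'+m''$ with $m',m''\ge0$.
\item[(B)] A cut from some $a_i$ to a gap between $a_j$ and $a_{j+1}$. One factor is a correlator of consecutive $a$'s, and the other contains all the zeros.
\item[(C)] A cut from a zero to a gap between $a_j$ and $a_{j+1}$. The factors contain $a_0,\dots,a_j$ and $a_{j+1},\dots,a_k$ respectively.
\end{enumerate}
The terms (B) and (C), and the terms (A) with $m'm''=0$, have total depth less than $k$. For $k=2$ they vanish, so over any field
\begin{equation}\label{two}
\bar\delta\psi_m[f|g]=\sum_{m'=1}^{m-1}\psi_{m'}[f]\wedge\psi_{m-m'}[g].
\end{equation}

The proof of the next lemma is dual to that of the Shirshov--Witt theorem on subalgebras of free Lie algebras.

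\begin{lem}\label{free}
\begin{enumerate}
\item Every graded quotient Lie coalgebra $\mathfrak l$ of $\bar G(F)$ has $H^j(\Lambda^\bullet\mathfrak l)=0$ for $j\ge2$.
\item Let $m=n-k\ge1$. Modulo $D_{k-1}$, every element of $P_n(F)\cap D_k$ is a sum of elements $\psi_m[w|x]$, where $x\in F^\times$ and $w\in T$ has length $k-1$ and satisfies
\begin{equation}\label{inv}
\sum_{w=w'w'',\ |w'|=i}\psi_{m'}(w')\otimes w''\in D_{i-1}\otimes T\qquad(i\ge1,\ m'\le n).
\end{equation}
\end{enumerate}
\end{lem}

{\bf Proof.} Filter $\mathfrak l$ by the images of the $D_k$, and let $\gr_{k,m}$ be the graded piece of depth $k$ and weight $k+m$. Fix $n$. The pieces with $m>kn$ form a coideal, so $\mathfrak q=\bigoplus_{1\le m\le kn}\gr_{k,m}$ is a quotient of $\gr\mathfrak l$. It agrees with $\gr\mathfrak l$ in weights $\le n$. By (A) and Lemma \ref{known}(2),
$$\Psi:\coLie(W)\To\mathfrak q,\qquad w\mapsto\sum_{m=1}^{n|w|}\psi_m(w),$$
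is a morphism of Lie coalgebras graded by depth. By Lemma \ref{known}(3) its image contains $\sum_mN^{-m}\psi_m(w)$ for every $N\ge1$. By Vandermonde's determinant it contains each $\psi_m(w)$, so $\Psi$ is surjective by Lemma \ref{known}(1).

The shuffle Hopf algebra $T$ therefore surjects onto the coenveloping Hopf algebra of $\mathfrak q$. Hence $T$ is a cofree $\mathfrak q$-comodule \cite[Theorem 4.7]{MM}, where the coaction removes initial segments. Splitting off the last letter gives an injective resolution
$$0\To\Q\To T\To T\otimes W\To0 .$$
So $\mathfrak q$ has no cohomology in degrees $\ge2$. This gives (1), as the filtration is finite in each weight. The resolution also shows that $H^1$, which is the kernel of the cobracket of $\mathfrak q$, is spanned by the $\Psi[w|x]$ with $w$ invariant. Invariance implies \eqref{inv}. Taking $\mathfrak l=\bar G(F)$ and the component of weight $n$, we get (2).\qed

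\begin{prop}\label{rational}
For all $n\ge2$ we have $P_n(F)\cap D_3\subset P_n^{\rm rat}(F)$.
\end{prop}

{\bf Proof.} It suffices to show, for $k\le3$ and $w$ as in Lemma \ref{free}(2), that $\psi_m[w|x]\in P_n^{\rm rat}(F)+D_{k-1}$. Put $\xi=\psi_m[w|t]$. Then $\Sp_x\xi=\psi_m[w|x]$ and $\Sp_0\xi\in D_{k-1}$. For $k=1$ we have $\bar\delta\xi=0$. For $k=2$ the same follows from \eqref{two} and \eqref{inv}.

Let $k=3$. We claim that $\bar\delta\xi$ is a combination of terms
\begin{equation}\label{error}
\psi_a[ct]\wedge\psi_b[g],\qquad c\in F^\times,\quad g\in F(t)^\times .
\end{equation}
The cuts (A) at $a_1$ cancel, by \eqref{inv} with $i=1$. The cuts (A) at $a_2$ give $\psi_{m'}(w)\wedge\psi_{m''}[t]$, and $\psi_{m'}(w)\in D_1\bar G(F)$ by \eqref{inv} with $i=2$. A nonzero cut (B) has the factor $\Cor(a_0,a_1,a_2)$ or $\Cor(a_1,a_2,a_3)$, which is a dilogarithm, and the factor $\psi_m[a_3]$ with $a_3\in F^\times t$. A nonzero cut (C) separates $a_0,a_1$ from $a_2,a_3$, and $a_3/a_2=t$. This proves the claim.

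Pass to the rational cover $t=s^{n!}$. For $1\le N\le n$ all $N$-th roots of $ct$ lie in $F(s)$. By \eqref{two} and the distribution relation, which holds in $G(F(s))$ by Corollary \ref{import},
$$\bar\delta\sum_{y^N=ct}\psi_{a+b}[y|g]=\sum_{j=1}^{a+b-1}N^{-j}\psi_j[ct]\wedge\psi_{a+b-j}[g].$$
By Vandermonde's determinant each term \eqref{error} is a combination of these. So $\bar\delta\xi=\bar\delta\eta$ for some $\eta\in D_2G_n(F(s))$, and $\xi-\eta\in P_n(F(s))$. The difference of its specializations at $s=x^{1/n!}$ and at $s=0$ is $\psi_m[w|x]$ modulo $D_2$.\qed

\section{Proofs of Theorems \ref{seven} and \ref{three}.}

We begin with a lemma which controls a possible failure of the Beilinson--Soul\'e conjecture.

\begin{lem}\label{ideal}
Let $B$ be a minimal algebra whose generators have positive weight and degree at most one. Let $\mathfrak l$ be the space of generators of degree one, and $J$ the kernel of $B\to\Lambda^\bullet\mathfrak l$. Suppose that the generators of degree $\le0$ have weight $\ge w$. Then $J\otimes_B\Q$ lies in degrees $\le0$ and weights $\ge w$. If $Y$ is a $B$-module in weights $\ge0$ with $H^{\ge2}Y(m)=0$ for $m\le n-w$, then $H^{\ge2}(J\otimes_BY)(n)=0$.
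\end{lem}

{\bf Proof.} Let $V$ be the space of generators of degree $\le0$. By minimality it generates a differential ideal, which is $J$. The algebra $\Lambda^\bullet\mathfrak l\otimes_B\Q$ has a model generated by $V[1]$, and $J\otimes_B\Q$ is its augmentation ideal shifted by $[-1]$. This gives the first assertion. So $J$ is an iterated extension of free modules on generators of degree $\le0$ and weight $\ge w$, which gives the second.\qed

\begin{prop}\label{onto}
For $n\ge2$ we have $H^{>0}\LL_n(F)=0$ and $H^{\ge2}A_F(n)=0$, and $r:G_n(F)\to L_n(F)$ is surjective.
\end{prop}

{\bf Proof.} We use induction on $n$ and replace $A_F$ by a minimal model. Let $B$ be the subalgebra generated by all generators of weight $<n$, those of weight $n$ and degree $\le0$, and $r(G_n(F))$. Its generators of degree one form a quotient of $\bar G(F)$ in weights $\le n$. By Lemma \ref{free}(1), and by Lemma \ref{ideal} with $Y=B$ and $w=2$, we have $H^{\ge2}B(n)=0$.

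The complex $U=A_F(n)/B(n)$ has zero differential. It is $L_n(F)/rG_n(F)$ in degree one, $H^{j-1}\LL_n(F)$ in each degree $j\ge2$, and zero otherwise. By Theorem \ref{kappa} the map $H^jA_F(n)\to U^j$ is zero. So for $j\ge1$ the space $U^j$ injects into $H^{j+1}B(n)=0$. Thus $A_F(n)=B(n)$.\qed

Write $A=A_F$, $A'=A_{F(t)}$ and $\bar L=L/L_1$. Let $J$ be the fiber of $A\to\Lambda^\bullet\bar L(F)$.

\begin{prop}\label{Lline}
\begin{enumerate}
\item The kernel of $r:G(F(t))\to L(F(t))$ is contained in $G(F)$.
\item There is an exact triangle $J\otimes_AA'\to A'\to\Lambda^\bullet\bar L(F(t))$.
\item $H^{\ge2}A'(m)=0$ for $m\le5$.
\end{enumerate}
\end{prop}

{\bf Proof.} By localization and homotopy invariance, $\N_{F(t)}$ is free over $\N_F$ on $1$ and the classes of the $t-a$. So $\N_{F(t)}\otimes_{\N_F}\Q$ is the square-zero algebra $\Q\oplus\Q[F][-1]$, and we get an exact triangle
$$\LL(F)\To\LL(F(t))\To\coLie(\Q[F]).$$
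The composite of $r$ with the second map is a morphism to a cofree Lie coalgebra which agrees with $\sigma$ in weight one. Hence it is $\sigma$. Propositions \ref{line} and \ref{onto} now give (1), and show that $r$ is surjective for $F(t)$. The triangle also shows that $\LL(F)\to\LL(F(t))$ is an isomorphism on $H^i$ for $i\ne0$ and injective on $H^0$. Therefore $\Lambda^\bullet\bar L(F)\otimes_AA'=\Lambda^\bullet\bar L(F(t))$, which is (2).

By Theorem \ref{krs}, in weights $\le5$ the space $\Lambda^{\ge2}\bar L(F(t))$ is spanned by the images of
$$\psi_1[f]\wedge\psi_1[g]=\bar\delta\psi_2[f|g],\qquad
\psi_1[f]\wedge\psi_2[g]=\tfrac12\bar\delta\bigl(\psi_3[f|g]-\psi_3[f^{-1}|g]\bigr).$$
So $\Lambda^\bullet\bar L(F(t))$ has no $H^{\ge2}$ in these weights. Now (3) follows by induction on $m$ from Lemma \ref{ideal}.\qed

\begin{prop}\label{key}
If $F$ satisfies $\mathrm{BS}(n-6)$, then $r$ is injective on $P_n^{\rm rat}(F)$ and on $D_3G_n(F)$.
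\end{prop}

{\bf Proof.} In a minimal model of $\N_F$, take a generator of degree $\le0$ of least weight. It is closed for reasons of degree and not exact by minimality. So the hypothesis says that such generators have weight $\ge n-5$, and Lemma \ref{ideal} applies to $J$ with $w=\max(2,n-5)$.

Let $X$ be the fiber of $\spe_0:A'\to A$, so that $A'=A\oplus X$ as $A$-modules. Since $X(0)=0$, the map $\spe_1$ takes $X$ to the augmentation ideal $A_+$. Let $Y$ be the fiber of $\spe_1:X\to A_+$. We prove the proposition by induction on $n$, together with the assertion
\begin{equation}\label{fiber}
H^{\ge2}Y(n)=0\qquad\text{if }n\le5 .
\end{equation}
Note that $Y$ vanishes in weights $0$ and $1$.

{\it Step 1. Every $\xi\in P_n^{\rm rat}(F)$ equals $\kappa(\spe_1\beta)$ for some $\beta\in H^1X(n)$.} Write $\xi=\Sp_1\tilde\xi-\Sp_0\tilde\xi$ with $\tilde\xi\in P_n(F(t))$. By Lemma \ref{ideal} and Proposition \ref{Lline}(3) we have $H^2(J\otimes_AA')(n)=0$. So by Proposition \ref{Lline}(2) the cocycle $r(\tilde\xi)$ lifts to a class $\alpha\in H^1A'(n)$. Then $r\kappa(\alpha)=r(\tilde\xi)$, so $\kappa(\alpha)-\tilde\xi$ is constant by Proposition \ref{Lline}(1). Theorem \ref{special} gives $\xi=\kappa(\spe_1\alpha-\spe_0\alpha)$. Take $\beta=\alpha-\spe_0\alpha$.

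{\it Step 2. If $\alpha\in H^1A(n)$ has $\pr\alpha=0$, then $\alpha\in\spe_1H^1X(n)$ and $\kappa(\alpha)=0$.} The class $\alpha$ comes from $H^1J(n)$. Consider
$$H^1(J\otimes_AX)(n)\xrightarrow{\ \spe_1\ }H^1(J\otimes_AA_+)(n)\To H^1J(n).$$
The first map is onto, because $H^2(J\otimes_AY)(n)=0$ by Lemma \ref{ideal} and by \eqref{fiber} in lower weights. The second is onto, because $H^1(J\otimes_A\Q)=0$. So $\alpha=\spe_1\beta$, where $\beta\in H^1X(n)$ comes from $J\otimes_AA'$. Then $r\kappa(\beta)=\pr\beta=0$, so $\kappa(\beta)$ is constant. Hence
$$\kappa(\alpha)=\Sp_1\kappa(\beta)=\Sp_0\kappa(\beta)=\kappa(\spe_0\beta)=0 .$$

{\it Step 3. Injectivity.} Let $\xi\in P_n^{\rm rat}(F)$ with $r(\xi)=0$. By Step 1, $\xi=\kappa(\alpha)$ for some $\alpha\in H^1A(n)$. Then $\pr\alpha=r(\xi)=0$, so $\xi=0$ by Step 2. Next let $\xi\in D_3G_n(F)$ with $r(\xi)=0$. Then $\bar\delta\xi$ lies in $\Lambda^2D_3$ and is killed by $\Lambda^2r$. By induction $\bar\delta\xi=0$. So $\xi\in P_n^{\rm rat}(F)$ by Proposition \ref{rational}, and $\xi=0$.

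{\it Step 4. Proof of \eqref{fiber}.} Let $n\le5$. By Step 3, Lemma \ref{known}(4) and Proposition \ref{onto}, $r$ is bijective in weights $\le n$. So $\pr H^1A(n)$ is contained in $rP_n(F)=rP_n^{\rm rat}(F)$. Steps 1 and 2 now show that $\spe_1:H^1X(n)\to H^1A(n)$ is onto. Since $X(n)$ and $A(n)$ have no $H^{\ge2}$, neither has $Y(n)$.\qed

{\bf Proof of Theorems \ref{seven} and \ref{three}.} Theorem \ref{three} is contained in Proposition \ref{key}. For $n\le7$ its hypothesis is empty, and $D_3G_n(F)=G_n(F)$ by Lemma \ref{known}(4). Together with Proposition \ref{onto} this gives Theorem \ref{seven}.\qed

{\bf Proof of Corollary \ref{ktheory}.} By $\mathrm{BS}(n)$ and Proposition \ref{onto}, the minimal model of $\N_F$ is $\Lambda^\bullet L(F)$ in weights $\le n$. In weight $n$, the map $\Lambda^jG(F)\to\Lambda^jL(F)$ is surjective for all $j$. It is bijective for $j\ge n-6$, because then every factor has weight at most seven. This gives (1).

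In (2) we have $P_m(F)=B_m(F)$ for $m\le n$. A nonzero element of least weight in the kernel of $r$ is killed by $\bar\delta$. If its weight were at most $n$ it would have depth one, contradicting Theorem \ref{three}. So $r$ is bijective in weights $\le n$. Finally, filter $\Lambda^\bullet G(F)$ by the number of factors of weight one. By Lemma \ref{free}(1), the inclusion of the displayed complex is a quasi-isomorphism on each graded piece.\qed

\section{Further Remarks.}\label{misc}

\begin{rem}
The map $r$ does not depend on how we constructed it. Let $r'$ be another natural family of morphisms $G\to L$, for the fields $F$ and $F(t)$, which is the identity in weight one. Suppose that $r=r'$ in weights $<n$. The values of $r-r'$ on $G_n(F(t))$ have zero cobracket, so they are constant. Changing one entry at a time, we see that $r-r'$ has a single value on all correlators with algebraically independent entries. The shuffle relations force this value to be zero. By the decomposition relation with $x$ generic, these correlators span $G_n(F)$ when $F$ has infinite transcendence degree. Since $L(F)$ and $L(F(t))$ inject into $L$ of any larger algebraically closed field, $r=r'$.
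\end{rem}

\begin{rem}
Let $E$ be any field of characteristic zero. By Theorem \ref{seven}, a motivic relation of weight at most seven among iterated integrals over $E$ follows from the explicit relations over a finite extension of $E$. Our argument does not show that it follows from those over $E$ itself.
\end{rem}

\begin{rem}
Granting the Beilinson--Soul\'e conjecture, Proposition \ref{key} reduces the bijectivity of $r$ in all weights to the equality $P_n(F)=P_n^{\rm rat}(F)$. This involves neither cycles nor $K$-theory, and it follows from the depth conjecture. Our proof of it stops at depth three for the following reason. In depth four, removing the error terms of $\psi_m[w|t]$ creates new terms $\psi_a[f]\wedge\psi_b[g]$ in which neither $f$ nor $g$ is a monomial in a root of $t$. Adjoining roots of all these functions gives a curve of positive genus, where Proposition \ref{line} is not available.
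\end{rem}

\end{document}
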